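\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\P{{\mathbb P}}
\def\cO{{\mathcal O}}
\def\fp{{\mathfrak p}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title{Positivity certificates of almost linear degree and polynomial optimization in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Our first contribution is an almost optimal degree bound for Hilbert's 17th problem in two variables. For every nonnegative $f\in\R[x_1,x_2]$ of degree at most $2d$, there is a nonzero polynomial $q$ of degree at most $2d(1+\ln d)$ such that $q^2f$ is a sum of four squares. Hilbert's bound of 1893 and its later refinements are quadratic in $d$, while linear growth is necessary. The proof rests on a quantitative version of Arason's theorem on orthogonal vector bundles over the projective plane. Our second contribution is a Positivstellensatz of degree $O(d\log d)$ for a fixed number of inequalities on an arbitrary fixed real algebraic surface. As a consequence, the semidefinite hierarchy with unknown denominators is {\em exact} at order $O(d\log d)$ in dimension two. No compactness, perturbation or attainment of the infimum is needed.
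\end{abstract}
\tableofcontents

\section{Introduction}
The subject of this paper is the degree of {\em exact} certificates of nonnegativity on semialgebraic sets that need not be compact. Our aim is to dispense with the small perturbation of the objective function on which the usual degree bounds rely.

A perturbation of size $\varepsilon$ is convenient, since it allows one to prescribe the denominator of the certificate or to omit it. But the resulting identity proves a weaker inequality than the one of interest, and its degree may blow up as $\varepsilon\downarrow0$. With an unknown denominator there is no need to perturb. One then faces an old question: {\em how large must the degree of the denominator be?} We answer it in dimension two, up to a logarithmic factor.

\paragraph{Background.}
Hilbert \cite{H88} showed that a nonnegative polynomial in two variables need not be a sum of squares (SOS) of polynomials. In 1893 he proved that it is an SOS of rational functions \cite{H93}, and four squares suffice \cite{Landau}. Artin \cite{Artin} solved the corresponding problem, Hilbert's 17th, in any number of variables. Krivine \cite{Krivine} and Stengle \cite{Stengle} extended the solution to basic semialgebraic sets
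\[
S(g,h):=\{x\in\R^n:\ g_1(x)\ge0,\dots,g_m(x)\ge0,\ h_1(x)=\dots=h_l(x)=0\}.
\]

\paragraph{SOS for optimization.}
Following Lasserre \cite{Lasserre} and Parrilo \cite{Parrilo}, such certificates are computed by semidefinite programming (SDP). For instance, Artin's theorem gives
\begin{equation}\label{eq:artin}
\inf_{x\in\R^n}f(x)=\sup\{\lambda:\ \sigma\,(f-\lambda)\text{ is SOS for some SOS }\sigma\ne0\}.
\end{equation}
Once $\lambda$ and $\deg\sigma$ are fixed, the condition on the right is an SDP. A degree bound in Hilbert's 17th problem tells us at which order this procedure is guaranteed to be exact.

\paragraph{Related works on degrees of denominators.}
For general $n$, Lombardi, Perrucci and Roy \cite{LPR} proved a bound that is a tower of five exponentials. For $n=2$ and $\deg f=2d$, Hilbert finds a nonnegative $f_1$ of degree at most $2d-4$ such that $ff_1$ is SOS, and repeats the argument with $f_1$. The multiplier $\sigma$ obtained in this way has degree about $d^2/2$; see de Klerk and Pasechnik \cite{dKP}. Blekherman, Smith and Velasco \cite{BSV} proved sharp bounds on curves and extended Hilbert's result to surfaces of minimal degree. Blekherman, Sinn, Smith and Velasco \cite{BSSV} improved Hilbert's bound and treated del Pezzo and ruled surfaces. Their bounds are still quadratic in $d$. The lower bounds of \cite{BGP,BSV} are linear, in the number of variables or in the degree.

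\paragraph{The non-compact case.}
Let $\theta:=1+\|x\|_2^2$. Building on Reznick \cite{R95} and on Putinar and Vasilescu \cite{PV}, Mai, Lasserre and Magron \cite{MLM} replace \eqref{eq:artin} by certificates for $\theta^k(f-\lambda+\varepsilon\theta^d)$. Their hierarchy handles non-compact sets and converges to a neighborhood of the optimal value when that value is attained. They also show that in general one cannot take $\varepsilon=0$. For unconstrained problems in two variables one can, by a theorem of Scheiderer \cite{Sch}. But then $k$ admits no bound in terms of the degree, even for sextics \cite{R05}.

\paragraph{Contribution.}
Our results are the following.

{\bf I.} In Section~\ref{sec:global} we show that every nonnegative $f\in\R[x_1,x_2]$ of degree at most $2d$ satisfies
\[
q^2f=p_1^2+p_2^2+p_3^2+p_4^2,\qquad q\neq0,\qquad \deg q\le 2d(1+\ln d).
\]
Some $f$ require $\deg q\ge\lfloor d/3\rfloor$, however many squares are allowed. So the optimal degree in Hilbert's 17th problem for ternary forms is $d^{1+o(1)}$. We know of no earlier bound that is $o(d^2)$.

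{\bf II.} In Section~\ref{sec:constrained} we obtain the order $O(d\log d)$ in the presence of inequality constraints, on every irreducible real algebraic surface. The constant depends only on the surface and on the number of inequalities.

{\bf III.} In Section~\ref{sec:pop} we deduce that \eqref{eq:artin} and its constrained analogue are exact at an order $O(d\log d)$ that does not depend on the coefficients of $f$ and $g$.

The longer proofs are collected in Appendix~\ref{sec:app}.

\paragraph{Comparison to other methods.}
\begin{enumerate}
\item Hilbert's descent lowers the degree by a constant at each step, and so takes about $d/2$ steps of cost $O(d)$. We replace the polynomial by a vector bundle with a quadratic form, and let its rank grow while its second Chern class falls. Halving the Chern class costs $O(d)$, and $O(\log d)$ halvings suffice.
\item The operations that we perform on bundles are classical. Reduction by isotropic subbundles is found in Knebusch \cite{Kn}. Removing cohomology by self-dual extensions underlies the monads of Horrocks and of Barth and Hulek \cite{BH}. Without its degree bound, Theorem~\ref{th:bundle} below is a case of Arason's theorem \cite{Arason}. What is new is the choice of the extensions and the resulting estimate. On curves we use a theorem of Witt \cite{Witt} and the descent of Cassels \cite{Cassels}, which Pfister \cite{Pfister} adapted to function fields.
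\item The bounds in \cite{MLM,MM} for non-compact sets, and the optimal bounds announced in \cite{TB} for compact sets, hold in every dimension but depend on $1/\varepsilon$. Ours involve no such parameter but are restricted to dimension two.
\end{enumerate}

\section{Notation, definitions and preliminaries}
We write $\R[x]_k$ for the polynomials of degree at most $k$ and $\Sigma[x]_k$ for the cone of sums of their squares. This cone is closed. For $\alpha\in\{0,1\}^m$ let $g^\alpha:=\prod_jg_j^{\alpha_j}$, and put
\[
P_k(g):=\Big\{\sum_{\alpha\in\{0,1\}^m}\sigma_\alpha g^\alpha:\ \sigma_\alpha\in\Sigma[x]_k\Big\}.
\]
We set $\ln^+t:=\max\{0,\ln t\}$. For real closed fields and quantifier elimination see \cite{BCR}.

\paragraph{Sheaves on the projective plane.}
Sheaves are coherent and, unless stated otherwise, live on the scheme $\P^2_\R$. We regard $\deg G:=c_1(G)$ and the second Chern character $\ch_2(G)$ as numbers. Both are additive in exact sequences. A subsheaf is {\em saturated} if the quotient is torsion-free. Saturating a subsheaf does not decrease its degree. Semistability refers to the slope $\deg/\rank$. We use the following standard facts; see \cite{HL}.
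\begin{itemize}
\item[(F1)] Reflexive sheaves are vector bundles. This applies to double duals, to saturated subsheaves of a vector bundle, and to kernels of maps from a vector bundle to a sheaf of pure dimension one. A map of vector bundles defined outside a finite set extends uniquely.
\item[(F2)] One has $\ch_2(\cO(t))=t^2/2$, and $\ch_2(G^\vee)=\ch_2(G)$ for a vector bundle $G$. A sheaf with finite support has degree $0$ and $\ch_2\ge0$. If $Q$ is a vector bundle on a smooth curve $Y\subset\P^2$ of degree $e$, then as a sheaf on $\P^2$ it has degree $e\rank Q$, and $\ch_2(Q)=\deg_YQ-\frac12e^2\rank Q$.
\item[(F3)] A torsion-free sheaf has a Harder--Narasimhan filtration, whose factors are torsion-free and semistable with decreasing slopes. A semistable $G\neq0$ satisfies Bogomolov's inequality $2\ch_2(G)\le(\deg G)^2/\rank G$.
\end{itemize}

\paragraph{Orthogonal bundles.}
An {\em orthogonal bundle} is a vector bundle $E$ with a symmetric form $b:E\otimes E\to\cO$ that identifies $E$ with $E^\vee$. Then $\deg E=0$, and $c(E):=c_2(E)=-\ch_2(E)$ is an integer. The Riemann--Roch formula reads
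\begin{equation}\label{eq:RR}
\chi(E(t))=\tfrac12(t+1)(t+2)\rank E-c(E).
\end{equation}
The bundle $E$ is semistable when it has no subsheaf of positive degree. In that case $c(E)\ge0$ by (F3).

A subsheaf is {\em isotropic} if $b$ vanishes identically on it. A {\em Lagrangian} is a saturated isotropic subsheaf of rank $\frac12\rank E$. We define
\[
\ell(E):=\min\{-\deg\Lambda:\ \Lambda\text{ is a Lagrangian of }E\},
\]
with $\ell(E)=+\infty$ if there is none. A nondegenerate real quadratic space $W$ is identified with the orthogonal bundle $W\otimes\cO$, and $\perp$ denotes the orthogonal sum.

\paragraph{Quadratic forms on real curves.}
A {\em real curve} means a smooth, projective, geometrically irreducible curve over $\R$. It may have no real points.

\begin{theorem}[Witt \cite{Witt}]\label{th:witt}
Let $Y$ be a real curve. A nondegenerate quadratic form of dimension at least three over $\R(Y)$ has a nontrivial zero if it is indefinite at all but finitely many points of $Y(\R)$. In particular, if $Y(\R)=\emptyset$ then $-1$ is a sum of two squares in $\R(Y)$.
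\end{theorem}

\section{Representation theorems}
In this section we state the representations for globally nonnegative polynomials and for polynomials nonnegative on a semialgebraic set. Both come from the following estimate, proved in Appendix~\ref{app:bundle}.

\begin{theorem}\label{th:bundle}
Let $E$ be a semistable orthogonal bundle of rank $r\ge1$ on $\P^2_\R$, and let $c:=c(E)$. There is a real quadratic space $W$, definite or zero, such that
\[
\ell(E\perp W)\le\min\Big\{\frac c2,\ \sqrt{\frac{rc}2}\Big(1+\frac12\ln^+\frac c{2r}\Big)\Big\}.
\]
\end{theorem}

The idea is simple. By \eqref{eq:RR}, $H^1(E(-j))\ne0$ for some $j\approx\sqrt{2c/r}$. Any nonzero class in this space lets us replace $(r,c)$ by $(r+2,c-j^2)$ at cost $j$. The product $rc$ does not increase. So lowering the Chern class from $t$ to $t-1$ costs at most about $\sqrt{rc/2}\,/t$, and the total is a harmonic sum.

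\subsection{Globally nonnegative polynomials}\label{sec:global}
\begin{theorem}\label{th:main}
Let $d\ge1$ and let $f\in\R[x_1,x_2]_{2d}$ be nonnegative on $\R^2$. There exist $q,p_1,\dots,p_4\in\R[x_1,x_2]$ with $q\ne0$ such that
\[
q^2f=p_1^2+p_2^2+p_3^2+p_4^2,\qquad \deg q\le\min\{(d-1)(d-2),\ 2d(1+\ln d)\}.
\]
\end{theorem}

The proof is given in Appendix~\ref{app:main} and has three steps:
\begin{enumerate}
\item Extend the quadratic form $f\cdot(u_1^2+\dots+u_4^2)$ across the curve $f=0$ to an orthogonal bundle $E$ with $c(E)\le2(d-1)(d-2)$.
\item Apply Theorem~\ref{th:bundle} to obtain a Lagrangian of $E\perp W$.
\item Read this Lagrangian as the graph of a rational isometry. Its denominator is $q$.
\end{enumerate}

\paragraph{Discussion about optimality.}
At most the logarithm can be saved in Theorem~\ref{th:main}. Lower bounds of linear order are known \cite{BSV}. For completeness we include a short argument in the spirit of \cite{R05,BGP}.

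\begin{proposition}\label{prop:lower}
For each $d\ge3$ there is a nonnegative $f\in\R[x_1,x_2]_{2d}$ such that $\sigma f$ is not SOS for any nonzero SOS $\sigma$ of degree less than $2\lfloor d/3\rfloor$.
\end{proposition}
\begin{proof}
Let $k:=\lfloor d/3\rfloor$ and $p(t):=\prod_{i=1}^k(t-i)$. Let
\[
\mathrm{Mo}(u,v,w):=u^4v^2+u^2v^4+w^6-3u^2v^2w^2
\]
be Motzkin's form, and put $f_\varepsilon:=\mathrm{Mo}(p(x_1),p(x_2),\varepsilon)\ge0$. Suppose that for each $\varepsilon>0$ some nonzero $\sigma_\varepsilon\in\Sigma[x]_{k-1}$ makes $\sigma_\varepsilon f_\varepsilon$ an SOS. After scaling, $\sigma_\varepsilon$ tends to a nonzero $\sigma\in\Sigma[x]_{k-1}$ along a sequence $\varepsilon\downarrow0$.

Fix $a\in\{1,\dots,k\}^2$ and substitute $x_i=a_i+\varepsilon y_i/p'(a_i)$. Then $\varepsilon^{-6}\sigma_\varepsilon f_\varepsilon$ tends coefficientwise to $\sigma(a)\mathrm{Mo}(y_1,y_2,1)$. This limit is SOS and $\mathrm{Mo}(y_1,y_2,1)$ is not, so $\sigma(a)=0$. Hence $\sigma$ is a sum of squares of polynomials of degree less than $k$ that vanish on a $k\times k$ grid. This forces $\sigma=0$, a contradiction.
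\end{proof}

\subsection{Polynomials nonnegative on a basic semialgebraic set}\label{sec:constrained}
From now on the equations $h$ generate a prime ideal $\fp\subset\R[x_1,\dots,x_n]$ of dimension two, and $X\subset\R^n$ is their real zero set. The surface may be singular and non-compact. The plane is the case $n=2$, $\fp=0$.

\begin{theorem}\label{th:psatz}
For every $m\ge1$ there is a constant $C=C(\fp,m)$ with the following property. Let $d\ge1$ and $g_1,\dots,g_m\in\R[x]_{2d}$, and suppose that no point of $X$ satisfies $g_1>0,\dots,g_m>0$. Then there are finitely many polynomials $u_{\alpha,i}$ of degree at most $Cd\ln(2d)$, not all in $\fp$, such that
\begin{equation}\label{eq:psatz}
\sum_{\alpha\in\{0,1\}^m}\Big(\sum_iu_{\alpha,i}^2\Big)g^\alpha\in\fp.
\end{equation}
In the plane, four squares for each $\alpha$ suffice.
\end{theorem}

The planar case is proved in Appendix~\ref{app:plane}, and the general case is deduced from it in Appendix~\ref{app:surface}.

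Let $S^\circ$ be the set of nonsingular points of $X$ at which all $g_j$ are positive. Recall that a polynomial outside $\fp$ cannot vanish on a nonempty open subset of $S^\circ$.

\begin{corollary}\label{cor:rep}
Let $m\geq 0$ and $f,g_1,\dots,g_m\in\R[x]_{2d}$. Assume that $S^\circ\ne\emptyset$ and that $f\ge0$ on $S(g,h)$. For every integer $k\ge C(\fp,m+1)\,d\ln(2d)$ there are $q_1,q_2\in P_k(g)$ with
\begin{equation}\label{eq:rep}
q_1f\equiv q_2\pmod\fp,\qquad q_1\notin\fp.
\end{equation}
\end{corollary}
\begin{proof}
Theorem~\ref{th:psatz} for $(g_1,\dots,g_m,-f)$ gives $q_2-q_1f\in\fp$. If $q_1\in\fp$, then also $q_2\in\fp$. All terms of $q_1$ and $q_2$ are nonnegative on $S^\circ$, so every $u_{\alpha,i}$ vanishes there and lies in $\fp$. This is excluded.
\end{proof}

\begin{remark}
Identity \eqref{eq:rep} certifies that $f\ge0$ on the closure of $S^\circ$. It is the direct analogue of Artin's representation. We claim no bound for the finer form $q_1f=f^{2s}+q_2$ of \cite{Stengle}, which also controls the zeros of $q_1$.
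\end{remark}

\section{Polynomial optimization}\label{sec:pop}
We now turn the two representations into hierarchies with a known order of exactness.

\subsection{Unconstrained case}
Let $f\in\R[x_1,x_2]_{2d}$ and $f^\star:=\inf_{\R^2}f\in\R\cup\{-\infty\}$. For $k\in\N$ define
\[
\rho^1_k:=\sup\{\lambda\in\R:\ \sigma\,(f-\lambda)\in\Sigma[x]_{k+d}\text{ for some }\sigma\in\Sigma[x]_k\setminus\{0\}\}.
\]

\begin{theorem}\label{th:unc}
The following statements hold:
\begin{enumerate}
\item If $k\ge2d(1+\ln d)$, then $\rho^1_k=f^\star$ for every $f$.
\item If $k<\lfloor d/3\rfloor$, then $\rho_k^1<f^\star$ for some $f$.
\end{enumerate}
\end{theorem}
\begin{proof}
A nonzero SOS is positive on a dense set, so $\rho^1_k\le f^\star$. If $f^\star$ is finite, Theorem~\ref{th:main} for $f-f^\star$ gives the first statement. The feasible values of $\lambda$ form an empty set or a half-line that is unbounded below. This set is closed, as one sees by normalizing $\sigma$. For the polynomial of Proposition~\ref{prop:lower} it does not contain $0$, whence $\rho^1_k<0\le f^\star$.
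\end{proof}

\subsection{Constrained case}
Let $f,g_1,\dots,g_m\in\R[x]_{2d}$ and $f^\star:=\inf\{f(x):x\in S(g,h)\}$. Define
\[
\rho_k^2:=\sup\{\lambda\in\R:\ q_1(f-\lambda)\equiv q_2\ (\mathrm{mod}\ \fp),\ q_1,q_2\in P_k(g),\ q_1\notin\fp\}.
\]

\begin{theorem}
Assume that $S^\circ$ is nonempty and dense in $S(g,h)$. Then $\rho_k^2=f^\star$ for all $k\ge C(\fp,m+1)\,d\ln(2d)$. The supremum is attained when $f^\star$ is finite.
\end{theorem}
\begin{proof}
Any admissible $q_1$ is positive on a dense subset of $S(g,h)$, so $\rho_k^2\le f^\star$. If $f^\star$ is finite, apply Corollary~\ref{cor:rep} to $f-f^\star$.
\end{proof}

\begin{remark}
Write the SOS weights by Gram matrices in a basis of $\R[x]_k$ modulo $\fp$. The condition $q_1\notin\fp$ can then be imposed by requiring the Gram matrices of $q_1$ to have total trace one. So each value of $\lambda$ is tested by one SDP, and one can bisect on $\lambda$. At the exact order the blocks have size $O(d^2\log^2d)$. Already for unconstrained problems, a quadratic degree bound gives blocks of size of order $d^4$.
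\end{remark}

\section{Examples}
\begin{example}\rm
For $d=2$, Theorem~\ref{th:main} gives a constant $q$. This recovers Hilbert's theorem that nonnegative ternary quartics are SOS, with four squares in place of his three. For $d=3$ it gives $\deg q\le2$. For Motzkin's polynomial, $q=\theta$ is a well-known denominator of this degree.
\end{example}

\begin{example}\rm
For $d=10$ the initial bundle has $r=4$ and $c\le144$. The table follows the proof of Theorem~\ref{th:bundle} from $c=144$, in the case where the first four extensions are semistable.
\[
\begin{array}{c|ccccc}
\text{step}&0&1&2&3&4\\\hline
r&4&6&8&10&12\\
c&144&63&27&11&2\\
rc&576&378&216&110&24\\
\text{cost }j&9&6&4&3&
\end{array}
\]
The remaining cost is at most $c/2=1$, so $\deg q\le23$ in this case. Using $j=2$ throughout would only give the bound $72$.
\end{example}

\section{Conclusion}
We have shown that in dimension two, exact certificates of nonnegativity exist in degree $O(d\log d)$, with or without constraints and regardless of compactness. In the plane this is optimal up to the logarithm.

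Two questions remain open. The first is whether the logarithm can be removed. The second is whether a bound $d^{1+o(1)}$ holds in every fixed dimension. Our argument does not extend as it stands, because on $\P^3$ the Riemann--Roch formula no longer produces classes in $H^1(E(-j))$ for large $j$.

\appendix
\section{Appendix}\label{sec:app}
\subsection{Proof of Theorem \ref{th:bundle}}\label{app:bundle}
Let $N$ be a saturated isotropic subsheaf of an orthogonal bundle $E$. Outside a finite set, $N$ is a subbundle and $N^\perp/N$ carries a nondegenerate form. By (F1), the {\em reduction}
\[
E_N:=(N^\perp/N)^{\vee\vee}
\]
is an orthogonal bundle of rank $\rank E-2\rank N$. It contains $N^\perp/N$, and the quotient has finite support. Note that $(E\perp W)_N=E_N\perp W$.

\begin{lemma}\label{lem:red}
With this notation:

\noindent(i) $c(E_N)\le c(E)+2\ch_2(N)$;

\noindent(ii) $\ell(E)\le\ell(E_N)-\deg N$;

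\noindent(iii) if $N\cong\cO(-j)$ with $j\ge0$, then $\ell(E_N)\le\ell(E)+j$.
\end{lemma}
\begin{proof}
(i) The inclusions $N^\perp/N\subset E_N$ and $E/N^\perp\subset N^\vee$ have cokernels of finite support. By (F2), $\ch_2(E)\le\ch_2(N)+\ch_2(E_N)+\ch_2(N^\vee)$, which is the claim.

(ii) Let $\Lambda$ be a Lagrangian of $E_N$. The preimage of $\Lambda\cap(N^\perp/N)$ in $N^\perp$ is isotropic, of rank $\frac12\rank E$ and degree $\deg\Lambda+\deg N$. Its saturation is a Lagrangian of $E$.

(iii) Let $\Lambda$ be a Lagrangian of $E$. If $N\subset\Lambda$, then $\Lambda/N$ is isotropic of half rank in $E_N$ and has degree $\deg\Lambda+j$. Otherwise $\Lambda\cap N=0$, and the map $\Lambda\to N^\vee=\cO(j)$ is nonzero because $\Lambda^\perp=\Lambda$. Its kernel $\Lambda\cap N^\perp$ has degree at least $\deg\Lambda-j$, and embeds in $E_N$ as an isotropic subsheaf of half rank. In both cases we conclude by saturating.
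\end{proof}

Let $E^+$ be the term of the Harder--Narasimhan filtration of $E$ that collects the factors of positive slope. It is saturated, and $E/E^+$ has no subsheaf of positive degree. One has $E^+=0$ exactly when $E$ is semistable.

\begin{lemma}\label{lem:HN}
The subsheaf $E^+$ is isotropic, the reduction of $E$ by $E^+$ is semistable, and $2\ch_2(E^+)\le(\deg E^+)^2$.
\end{lemma}
\begin{proof}
Every nonzero torsion-free quotient of $E^+$ has positive degree. Dually, every nonzero subsheaf of $(E^+)^\vee$ has negative degree. So the map $E^+\to(E^+)^\vee$ given by $b$ is zero. The reduction agrees outside a finite set with a subsheaf of $E/E^+$, so it has no subsheaf of positive degree. Finally, let the factors of $E^+$ have ranks $\rho_i$ and degrees $\delta_i>0$. By (F3), $2\ch_2(E^+)\le\sum_i\delta_i^2/\rho_i\le(\sum_i\delta_i)^2$.
\end{proof}

The next lemma reverses a reduction. It is essential that no quadratic condition is imposed on $\xi$, so that any real class will do.

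\begin{lemma}\label{lem:ext}
Let $E$ be an orthogonal bundle and $\xi\in H^1(E(-j))$. There is an orthogonal bundle $\widetilde E$ with an isotropic subbundle $N\cong\cO(-j)$ such that $\widetilde E_N\cong E$ and the extension
\begin{equation}\label{eq:ext}
0\to E\to\widetilde E/N\to N^\vee\to0
\end{equation}
has class $\xi$. Moreover $c(\widetilde E)=c(E)-j^2$.
\end{lemma}
\begin{proof}
Let $N:=\cO(-j)$ and equip $N\oplus E\oplus N^\vee$ with the quadratic form $(u,e,v)\mapsto2uv+b(e,e)$. For a local section $\eta$ of $E\otimes N$ put
\[
T_\eta(u,e,v):=\big(u-b(\eta,e)-\tfrac12b(\eta,\eta)v,\ e+\eta v,\ v\big).
\]
Expanding shows that $T_\eta$ is an isometry and that $T_\eta T_{\eta'}=T_{\eta+\eta'}$. Represent $\xi$ by a \v Cech cocycle $(\xi_{ik})$. Then $(T_{\xi_{ik}})$ is a cocycle of isometries, and it glues local copies of $N\oplus E\oplus N^\vee$ to an orthogonal bundle $\widetilde E$.

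Each $T_\eta$ fixes $N$ and induces the identity on $N^\perp/N=E$. On the quotient by $N$ it acts as $(e,v)\mapsto(e+\eta v,v)$, so \eqref{eq:ext} has class $\xi$. By additivity, $\ch_2(\widetilde E)=\ch_2(E)+j^2$.
\end{proof}

\begin{lemma}\label{lem:triv}
A semistable orthogonal bundle $E$ with $c(E)=0$ is a constant quadratic space.
\end{lemma}
\begin{proof}
By Serre duality and semistability, $h^2(E)=h^0(E(-3))=0$. So $h^0(E)\ge r:=\rank E$ by \eqref{eq:RR}. Let $G\subset E$ be generated by the global sections, and let $\rho:=\rank G$. Choose $\rho$ generically independent sections. The map $\cO^\rho\to G^{\vee\vee}$ has nonzero determinant and $\deg G\le0$, so it is an isomorphism. Thus $G\cong\cO^\rho$ and $h^0(E)=\rho$, whence $\rho=r$. The map $\cO^r\to E$ has a nonzero constant determinant, so $E\cong\cO^r$. A form on $\cO^r$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bundle}]
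We construct semistable orthogonal bundles $E_0=E,E_1,\dots$, with $r_i:=\rank E_i$ and $c_i:=c(E_i)\ge0$. We stop when $c_i=0$.

\smallskip\noindent
1. {\em One step.} Suppose $c_i>0$. Let $j=j_i$ be the largest integer with $r_i(j-1)(j-2)<2c_i$. Then
\begin{equation}\label{eq:j}
j\ge2\qquad\text{and}\qquad r_ij^2\ge r_ij(j-1)\ge2c_i.
\end{equation}
By \eqref{eq:RR}, $\chi(E_i(-j))<0$, so there is a nonzero $\xi\in H^1(E_i(-j))$. Let $\widetilde E$ and $N$ be given by Lemma~\ref{lem:ext}. Put $G:=\widetilde E^+$ and $\delta=\delta_i:=\deg G\ge0$. We define $E_{i+1}:=\widetilde E_G$, which is semistable by Lemma~\ref{lem:HN}.

We claim that $\delta\le j$, and that $\delta=j$ implies $\rank G\ge2$. The kernel $N^\perp$ of $\widetilde E\to N^\vee$ is an extension of $E_i$ by $\cO(-j)$, so it has no subsheaf of positive degree. Hence $\deg(G\cap N^\perp)\le0$, while the image of $G$ in $N^\vee=\cO(j)$ has degree at most $j$. This gives $\delta\le j$. If $\delta=j$ and $\rank G=1$, then $G\cong\cO(j)$ maps isomorphically onto $N^\vee$. This splits \eqref{eq:ext}, contrary to $\xi\ne0$.

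By Lemmas~\ref{lem:red}(i), \ref{lem:HN} and \ref{lem:ext},
\begin{equation}\label{eq:step}
c_{i+1}\le c_i-j^2+\delta^2\le c_i-j(j-\delta),\qquad r_{i+1}=r_i+2-2\rank G.
\end{equation}
For every quadratic space $W$, parts (iii) and (ii) of Lemma~\ref{lem:red} give
\begin{equation}\label{eq:cost}
\ell(E_i\perp W)\le\ell(\widetilde E\perp W)+j\le\ell(E_{i+1}\perp W)+j-\delta.
\end{equation}

\smallskip\noindent
2. {\em Termination.} By \eqref{eq:step}, $c_i$ never increases. If it stays the same, then $\delta=j$ and the rank drops. So $c_T=0$ for some $T$, and $E_T$ is a constant quadratic space, possibly zero, by Lemma~\ref{lem:triv}. Let $W$ be the same space with the opposite form. The diagonal is a Lagrangian of $E_T\perp W$ of degree zero. By \eqref{eq:cost} and \eqref{eq:step},
\begin{equation}\label{eq:sum}
\ell(E\perp W)\le\sum_{i<T}(j_i-\delta_i)\le\sum_{i<T}\frac{c_i-c_{i+1}}{j_i}.
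\end{equation}
If $W$ is indefinite, we reduce it by a constant isotropic line. By Lemma~\ref{lem:red}(iii) with $j=0$, this does not increase $\ell(E\perp W)$. So we may take $W$ definite or zero.

\smallskip\noindent
3. {\em The estimate.} We may assume $c>0$. We claim that $r_{i+1}c_{i+1}\le r_ic_i$. This is clear if $G\ne0$. If $G=0$, then \eqref{eq:j} gives
\[
r_{i+1}c_{i+1}=(r_i+2)(c_i-j^2)\le r_ic_i+2c_i-r_ij^2\le r_ic_i.
\]
Hence $r_ic_i\le rc$ for all $i$. With $\kappa:=\sqrt{rc/2}$ we obtain $j_i\ge\sqrt{2c_i/r_i}\ge c_i/\kappa$. Thus $1/j_i\le\psi(c_i)$, where $\psi(t):=\min\{1/2,\kappa/t\}$. Since $\psi$ is non-increasing, \eqref{eq:sum} yields
\[
\ell(E\perp W)\le\int_0^c\psi(t)\,dt\le\min\Big\{\frac c2,\ \kappa\Big(1+\ln^+\frac c{2\kappa}\Big)\Big\}.
\]
It remains to note that $c/(2\kappa)=\sqrt{c/(2r)}$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}\label{app:main}
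\begin{proof}
Let $F$ be the homogenization of $f$ in degree $2d$. The set of $f$ for which the conclusion holds is closed. Indeed, along a convergent sequence we can scale $q$ to norm one. The $p_i$ are then bounded, and we pass to a subsequence. We may therefore assume that $F$ is positive definite and that $Y:=\{F=0\}$ is smooth. Then $Y$ is a real curve without real points, of genus $\gamma=(2d-1)(d-1)$.

\smallskip\noindent
1. {\em The bundle.} A bar denotes complex conjugation on $\C(Y)=\R(Y)\otimes\C$ and on divisors of $Y_\C$. By Theorem~\ref{th:witt} there is $\phi_0\in\C(Y)$ with $\phi_0\bar\phi_0=-1$. If $A$ is its polar divisor, then $\dv\phi_0=\bar A-A$. Choose a point $z\in Y(\C)$ and an integer multiple $B$ of $z+\bar z$ with $\deg(A+B)\in\{\gamma,\gamma+1\}$. By Riemann--Roch there is a nonzero $u\in\C(Y)$ with $A':=A+B+\dv u\ge0$. The function $\phi:=\phi_0\bar u/u$ satisfies
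\[
\phi\bar\phi=-1,\qquad\dv\phi=\overline{A'}-A'.
\]
So $\phi$ has degree at most $\gamma+1$ as a map to $\P^1$.

Let $M\subset\cO_Y^4$ be the subbundle of rank two with generic fibre
\[
\{w\in\R(Y)^4:\ w_3+iw_4=\phi\,(w_1+iw_2)\}.
\]
It is isotropic for the standard scalar product. Over $\C$, in the coordinates $w_1\pm iw_2$ and $w_3\pm iw_4$, it is the direct sum of the line subbundles spanned by $(1,\phi)$ and $(1,\bar\phi)$. Hence $\deg_YM=-2\deg\phi\ge-2(\gamma+1)$.

Put $Q:=(\cO_Y^4/M)(d)$ and
\[
E:=\ker\big(\cO(d)^4\to Q\big),\qquad b(v,v'):=\frac{v\cdot v'}F.
\]
By (F1), $E$ is a vector bundle. The form $b$ is regular on $E$, because $v\cdot v'$ vanishes on $Y$ for local sections $v,v'$ of $E$. By (F2), $\deg E=4d-2\cdot2d=0$. So $\det b$ is a nonzero constant, and $E$ is an orthogonal bundle.

We have $\deg_YQ=4d^2-\deg_YM$, so $\ch_2(Q)=-\deg_YM$ by (F2). Therefore
\[
c(E)=\ch_2(Q)-2d^2\le2(\gamma+1)-2d^2=2(d-1)(d-2).
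\]
The form $b$ is positive definite at every real point. So $E$ has no nonzero isotropic subsheaf, and it is semistable by Lemma~\ref{lem:HN}.

\smallskip\noindent
2. {\em The Lagrangian.} We apply Theorem~\ref{th:bundle} with $r=4$ and $c\le2(d-1)(d-2)\le2d^2$. It gives $W$ and a Lagrangian $\Lambda\subset E\perp W$ with
\[
k:=-\deg\Lambda\le\min\{(d-1)(d-2),\ 2d(1+\ln d)\}.
\]
At a general real point the fibre of $E\perp W$ has an isotropic subspace of half dimension, so its signature is zero. Hence $W$ is $\R^4$ with the form $-(w_1^2+\dots+w_4^2)$, and $\Lambda$ is a vector bundle of rank four.

\smallskip\noindent
3. {\em The certificate.} The projection $\pi:\Lambda\to E$ is injective, because $W$ has no nonzero isotropic subsheaf. Its determinant is a nonzero form $q$ of degree $k$. By Cramer's rule, $q\pi^{-1}$ is a regular map $E\to\Lambda(k)$.

The vector $s:=(F,0,0,0)$ vanishes on $Y$, so it is a global section of $E(d)$, and $b(s,s)=F$. Its image under $q\pi^{-1}$ is a section $(qs,p)$ of $\Lambda(k+d)$, where $p=(p_1,\dots,p_4)$ consists of forms of degree $k+d$. Since $\Lambda$ is isotropic,
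\[
q^2F-(p_1^2+p_2^2+p_3^2+p_4^2)=0.
\]
Dehomogenizing completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{th:psatz} in the plane}\label{app:plane}
We need a substitute for the subbundle $M$ used above. The following is a version of Cassels' bound for small zeros \cite{Cassels,Pfister}. In this lemma all degrees are taken on the curve.

\begin{lemma}\label{lem:cassels}
Let $Y$ be a real curve of genus $\gamma$. Let $V$ be a vector bundle of even rank $r$ on $Y$, with a symmetric form $b:V\otimes V\to L$ with values in a line bundle. Assume that $b$ is hyperbolic at the generic point. Let $T\ge\max\{1,\gamma,\deg L,-\deg V\}$ be an integer. Then $V$ has an isotropic subbundle of rank $r/2$ and degree at least $-C_rT$, where $C_r$ depends only on $r$.
\end{lemma}
\begin{proof}
Take $C_0=0$, and let $r\ge2$. Let $N\subset V$ be an isotropic line subbundle of maximal degree, and put $a:=4rT$. We claim that $\deg N\ge-a$. Suppose not.

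Using points with residue field $\C$, choose a line bundle $A$ of degree $a$ and a reduced effective divisor $B$ of degree $a+2T$. The local sections of $V\otimes A$ whose restriction to $B$ lies in $N\otimes A$ form a sheaf with Euler characteristic
\[
\deg V+ra-(r-1)(a+2T)+r(1-\gamma)\ge a-(3r-1)T+r>0.
\]
Let $t$ be a nonzero global section of this sheaf. It is not a section of $N\otimes A$, which has negative degree. Also $b(t,t)\ne0$, since otherwise $t$ would span an isotropic line subbundle of degree at least $-a$. So
\[
R(e):=b(t,t)\,e-2b(e,t)\,t
\]
defines a nonzero map $N\to V\otimes A^2\otimes L$, and its image is isotropic.

Near a point of $B$ with local parameter $\tau$, write $t=ue+\tau w$, where $e$ generates $N$. Expanding gives $R(e)=\tau^2\big(b(w,w)e-2b(e,w)w\big)$. Thus $R$ vanishes twice along $B$. We obtain an isotropic line subbundle of $V$ of degree at least
\[
\deg N+2(a+2T)-2a-\deg L>\deg N.
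\]
This contradiction proves the claim.

The bundle $N^\perp/N$ is generically hyperbolic by Witt cancellation. Since $V/N^\perp$ embeds in $N^\vee\otimes L$, we have $\deg(N^\perp/N)\ge\deg V-\deg L\ge-2T$. Apply induction to $N^\perp/N$ with $2T$ in place of $T$, and take the preimage in $N^\perp$. This gives the lemma with $C_r=4r+2C_{r-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:psatz} for $n=2$, $\fp=0$]
Implied constants depend only on $m$.

\smallskip\noindent
1. {\em General position.} Let $G_j$ be the homogenization of $g_j$ in degree $2d$. The subset of $\P^2(\R)$ where all $G_j$ are positive is open and misses $\R^2$, so it is empty. As in Appendix~\ref{app:main}, the existence of a nontrivial identity \eqref{eq:psatz} of given degree, with four squares for each $\alpha$, is a closed condition on $g$. So we may subtract small generic positive definite forms from the $G_j$. We may then assume that the curves $Y_j:=\{G_j=0\}$ are smooth and distinct, and that at each real point some $G_j$ is negative.

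\smallskip\noindent
2. {\em The bundle.} Let $r:=4\cdot2^m$ and $\mathbf1:=(1,\dots,1)$, and put
\[
V:=\bigoplus_{\alpha\in\{0,1\}^m}\cO(|\alpha|d)^4,\qquad b(v,v'):=\sum_\alpha\frac{v_\alpha\cdot v'_\alpha}{G^\alpha}.
\]
At a general real point, $b$ has signature $4\prod_j(1+\operatorname{sign}G_j)=0$.

The form $G^{\mathbf1}b$ is regular, with values in $\cO(2md)$. Its restriction to $Y_j$ factors through the quotient
\[
V_j:=\bigoplus_{\alpha_j=1}\cO_{Y_j}(|\alpha|d)^4.
\]
At the generic point of $Y_j$, the induced form on $V_j$ is the sum of four copies of $\bigotimes_{i\ne j}\langle1,G_i\rangle$. Its signature is zero at all but finitely many real points of $Y_j$, since some $G_i$ with $i\ne j$ is negative there. By Theorem~\ref{th:witt} we can split off hyperbolic planes until a binary form remains. The full form has dimension divisible by four and square determinant. So this binary form has determinant $-1$ and is hyperbolic too.

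The genus of $Y_j$ and the degrees of $\cO_{Y_j}(2md)$ and $V_j$ are $O(d^2)$. Lemma~\ref{lem:cassels} gives an isotropic subbundle $M_j\subset V_j$ of half rank such that $Q_j:=V_j/M_j$ has rank $r/4$ and $\deg_{Y_j}Q_j\le O(d^2)$. Define
\[
E:=\ker\Big(V\to\bigoplus_jQ_j\Big).
\]
This is a vector bundle by (F1). The form $b$ is regular on $E$ at the generic point of each $Y_j$, hence everywhere. The map $V\to\bigoplus_jQ_j$ is onto outside a finite set. By (F2),
\[
\deg E=\frac{rmd}2-m\cdot\frac r4\cdot2d=0,
\]
so $E$ is an orthogonal bundle. Again by (F2),
\[
c(E)\le-\ch_2(V)+\sum_j\ch_2(Q_j)\le\sum_j\deg_{Y_j}Q_j\le O(d^2).
\]

\smallskip\noindent
3. {\em The certificate.} The bundle $E$ has a nonzero saturated isotropic subsheaf $I$ with $-\deg I\le O(d\ln(2d))$. Indeed, if $E$ is not semistable, take $I=E^+$. Otherwise take the Lagrangian from Theorem~\ref{th:bundle}, where $W=0$ because $E$ has signature zero.

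Choose a sum $V'$ of $\rank I$ of the line bundle summands of $V$ such that the projection $\pi:I\to V'$ is generically bijective. Its determinant has degree $k=\deg V'-\deg I\le O(d\ln(2d))$. Restrict the injective map $(\det\pi)\pi^{-1}:V'\to I(k)$ to one summand $\cO(e)$, where $e\geq0$. We obtain a nonzero section $v$ of $I(k-e)$, whose coordinates are forms of degree at most $k+md$. Multiplying $b(v,v)=0$ by $G^{\mathbf1}$ gives
\[
\sum_\alpha(v_\alpha\cdot v_\alpha)\,G^{\mathbf1-\alpha}=0.
\]
After dehomogenization this is \eqref{eq:psatz}.
\end{proof}

\subsection{Proof of Theorem \ref{th:psatz} on an arbitrary surface}\label{app:surface}
\begin{proof}
We project to the plane and use quantifier elimination. An ultrafilter keeps track of the constants, which depend only on $\fp$ and $m$.

\smallskip\noindent
1. {\em Projection.} Let $K$ be the fraction field of $\R[x]/\fp$. After renumbering the variables, $K=\R(x_1,x_2)(\xi)$, where $\xi$ has a monic minimal polynomial $\Pi$ of some degree $e$. Choose a nonzero $\Delta\in\R[x_1,x_2]$ such that, with $B:=\R[x_1,x_2,1/\Delta]$, one has $\Pi\in B[t]$ and $x_i\in B[\xi]$ for all $i$.

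Each $g_j$ equals $\Gamma_j(\xi)$ in $K$ for a unique $\Gamma_j\in B[t]$ of degree less than $e$. Multiplication by $x_i$ is a fixed matrix over $B$ in the basis $1,\xi,\dots,\xi^{e-1}$. So the coefficients of $\Gamma_j$ have the form $p/\Delta^s$, with $\deg p$ and $s$ both $O(d)$.

Let $a$ be the vector of all coefficients of $\Pi,\Gamma_1,\dots,\Gamma_m$. By quantifier elimination there are integer polynomials $\psi_1,\dots,\psi_N$, depending only on $e$ and $m$, whose signs at a coefficient vector decide the formula
\begin{equation}\label{eq:formula}
\exists t:\quad\Pi(t)=0,\quad\Gamma_1(t)>0,\ \dots,\ \Gamma_m(t)>0
\end{equation}
in the same way in every real closed field.

\smallskip\noindent
2. {\em An ordering.} Suppose the theorem fails. Then for every $\nu\ge1$ there is a tuple $g^{(\nu)}$ of degree at most $2d_\nu$ that satisfies the hypothesis, but has no identity \eqref{eq:psatz} with $\deg u_{\alpha,i}\le\nu D_\nu$, where $D_\nu:=d_\nu\ln(2d_\nu)$. In particular no $g_j^{(\nu)}$ lies in $\fp$.

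Fix a non-principal ultrafilter on the indices $\nu$; ``almost all'' refers to it. Consider the sequences $(u_\nu)$ in $K$ for which $u_\nu$ is a quotient of polynomials of degree $O(D_\nu)$, with a constant depending on the sequence. Identify two sequences that agree for almost all $\nu$. The result is a field $\mathbb K\supset K$. It contains the nonzero elements $g_j:=(g_j^{(\nu)})$ and the entries of $a:=(a^{(\nu)})$.

Suppose that $-1$ were a finite sum of terms $u^2g^\alpha$ in $\mathbb K$. Clearing denominators would give identities \eqref{eq:psatz} of degree $O(D_\nu)$ for almost all $\nu$, which is excluded. So the preordering generated by the $g_j$ is proper, and $\mathbb K$ has an ordering in which all $g_j$ are positive. In its real closure, \eqref{eq:formula} holds with $t=\xi$.

\smallskip\noindent
3. {\em Contradiction.} Let $\epsilon_i\in\{0,\pm1\}$ be the sign of $\psi_i(a)$ in this ordering. If $\epsilon_i=0$, then $\psi_i(a^{(\nu)})=0$ for almost all $\nu$. For a suitable $s_\nu=O(d_\nu)$, consider the polynomials
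\[
w_0^{(\nu)}:=\Delta^2,\qquad w_i^{(\nu)}:=\epsilon_i\,\Delta^{2s_\nu}\psi_i(a^{(\nu)})\quad(\epsilon_i\ne0).
\]
They lie in $\R[x_1,x_2]$, have degree $O(d_\nu)$, and define positive elements $w_i$ of $\mathbb K$.

For almost all $\nu$, the $w_i^{(\nu)}$ are not simultaneously positive at any $z\in\R^2$. Otherwise each $\psi_i(a^{(\nu)}(z))$ would have sign $\epsilon_i$, so \eqref{eq:formula} would hold over $\R$ for the coefficients $a^{(\nu)}(z)$. A solution $t$ defines a homomorphism $B[\xi]\to\R$. This gives a point of $X$ at which all $g_j^{(\nu)}$ are positive, contrary to the hypothesis.

The planar case now gives, for almost all $\nu$, an identity
\[
\sum_\beta\sum_{i=1}^4\big(u^{(\nu)}_{\beta,i}\big)^2\big(w^{(\nu)}\big)^\beta=0,
\]
where the $u^{(\nu)}_{\beta,i}\in\R[x_1,x_2]$ have degree $O(D_\nu)$ and are not all zero. The number of terms does not depend on $\nu$. So the identity holds in $\mathbb K$, and at least one of its terms is nonzero there. All terms are nonnegative in the ordering, which is a contradiction.
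\end{proof}

\begin{thebibliography}{99}
\bibitem{Arason} J.~Kr.~Arason. Der Wittring projektiver R\"aume. {\em Math. Ann.} 253, 1980.
\bibitem{Artin} E.~Artin. \"Uber die Zerlegung definiter Funktionen in Quadrate. {\em Abh. Math. Sem. Univ. Hamburg} 5, 1927.
\bibitem{BH} W.~Barth and K.~Hulek. Monads and moduli of vector bundles. {\em Manuscripta Math.} 25, 1978.
\bibitem{BGP} G.~Blekherman, J.~Gouveia and J.~Pfeiffer. Sums of squares on the hypercube. {\em Math. Z.} 284, 2016.
\bibitem{BSSV} G.~Blekherman, R.~Sinn, G.~G.~Smith and M.~Velasco. Nonnegativity certificates on real algebraic surfaces. Preprint, 2024.
\bibitem{BSV} G.~Blekherman, G.~G.~Smith and M.~Velasco. Sharp degree bounds for sum-of-squares certificates on projective curves. {\em J. Math. Pures Appl.} 129, 2019.
\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy. {\em Real Algebraic Geometry}. Springer, 1998.
\bibitem{Cassels} J.~W.~S.~Cassels. Bounds for the least solutions of homogeneous quadratic equations. {\em Proc. Cambridge Philos. Soc.} 51, 1955.
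\bibitem{dKP} E.~de Klerk and D.~V.~Pasechnik. Products of positive forms, linear matrix inequalities, and Hilbert 17th problem for ternary forms. {\em European J. Oper. Res.} 157, 2004.
\bibitem{H88} D.~Hilbert. \"Uber die Darstellung definiter Formen als Summe von Formenquadraten. {\em Math. Ann.} 32, 1888.
\bibitem{H93} D.~Hilbert. \"Uber tern\"are definite Formen. {\em Acta Math.} 17, 1893.
\bibitem{HL} D.~Huybrechts and M.~Lehn. {\em The Geometry of Moduli Spaces of Sheaves}, 2nd ed. Cambridge University Press, 2010.
\bibitem{Kn} M.~Knebusch. Symmetric bilinear forms over algebraic varieties. {\em Queen's Papers in Pure and Appl. Math.} 46, 1977.
\bibitem{Krivine} J.-L.~Krivine. Anneaux pr\'eordonn\'es. {\em J. Analyse Math.} 12, 1964.
\bibitem{Landau} E.~Landau. \"Uber die Darstellung definiter Funktionen durch Quadrate. {\em Math. Ann.} 62, 1906.
\bibitem{Lasserre} J.-B.~Lasserre. Global optimization with polynomials and the problem of moments. {\em SIAM J. Optim.} 11, 2001.
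\bibitem{LPR} H.~Lombardi, D.~Perrucci and M.-F.~Roy. An elementary recursive bound for effective Positivstellensatz and Hilbert's 17th problem. {\em Mem. Amer. Math. Soc.} 263, 2020.
\bibitem{MLM} N.~H.~A.~Mai, J.-B.~Lasserre and V.~Magron. Positivity certificates and polynomial optimization on non-compact semialgebraic sets. {\em Math. Program.} 194, 2022 (arXiv, 2019).
\bibitem{MM} N.~H.~A.~Mai and V.~Magron. On the complexity of Putinar--Vasilescu's Positivstellensatz. {\em J. Complexity} 72, 2022.
\bibitem{Parrilo} P.~A.~Parrilo. {\em Structured Semidefinite Programs and Semialgebraic Geometry Methods in Robustness and Optimization}. PhD thesis, Caltech, 2000.
\bibitem{Pfister} A.~Pfister. Small zeros of quadratic forms over algebraic function fields. {\em Acta Arith.} 79, 1997.
\bibitem{PV} M.~Putinar and F.-H.~Vasilescu. Solving moment problems by dimensional extension. {\em Ann. of Math.} 149, 1999.
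\bibitem{R95} B.~Reznick. Uniform denominators in Hilbert's seventeenth problem. {\em Math. Z.} 220, 1995.
\bibitem{R05} B.~Reznick. On the absence of uniform denominators in Hilbert's 17th problem. {\em Proc. Amer. Math. Soc.} 133, 2005.
\bibitem{Sch} C.~Scheiderer. Sums of squares on real algebraic surfaces. {\em Manuscripta Math.} 119, 2006.
\bibitem{Stengle} G.~Stengle. A Nullstellensatz and a Positivstellensatz in semialgebraic geometry. {\em Math. Ann.} 207, 1974.
\bibitem{TB} A.~Taveira Blomenhofer, S.~Gribling, D.~Henrion, M.~Korda, P.~Kumar, V.~Magron, L.~Slot, L.~F.~Vargas and J.~Vera. Optimal degree bounds for sum-of-squares representations. arXiv:2610.24638, 2026.
\bibitem{Witt} E.~Witt. Theorie der quadratischen Formen in beliebigen K\"orpern. {\em J. Reine Angew. Math.} 176, 1937.
\end{thebibliography}
\end{document}
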